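\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\Ex}{\mathbb{E}}
\newcommand{\List}{\mathcal{L}}
\newcommand{\Fam}{\mathcal{F}}

\begin{document}
\title{A Tight Cell-Probe Lower Bound for Dynamic Fractional Cascading\\ via Predecessor Queries with a Common Key}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the \textit{Iterated Search} problem every node of a bounded-degree graph holds a sorted set, and a query asks for the predecessor of one key in each of the $k$ sets along a path. When the sets are static, fractional cascading answers every search after the first in constant time. When they are dynamic, the best known cost has been $O(\log\log n)$ per set since the work of Mehlhorn and N\"aher. This paper proves that this cost is optimal in the cell-probe model. Searching along a root-to-leaf path of a complete binary tree of height $k\le\frac12\log n$ requires $\Omega(k\log\log n)$ probes, which is $\Omega(\log n\log\log n)$ for trees of logarithmic height. The bound holds for randomized data structures with polylogarithmic update time and unlimited space, even if the whole path is given in advance and only $O(\log\log n)$ bits of the answer are required. The strongest previously published bound, $\Omega(\log n\sqrt{\log\log n})$ by Afshani, is for pointer machines.

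The main idea is to classify each probe by how many other queries make the same probe, and by where those queries lie. Every set on the path is shown to need $\Omega(\log\log n)$ probes of its own classes, and almost no probe belongs to two sets.

As a consequence, in the problem of predecessor search on dynamic subsets of an ordered list, searching for the same node in $k$ subsets can cost as much as $k$ unrelated searches.
\end{abstract}

\section{Introduction}\label{sec:intro}

Locating one key in many sorted sets is a basic step in data structures. Range trees, segment trees and point location structures all walk down a tree and search a set at every node they visit. For static sets, the \emph{fractional cascading} technique of Chazelle and Guibas~\cite{CG86} removes almost all of this cost, as each search after the first takes constant time.

For sets that change, no comparable saving is known. The dynamic version of Mehlhorn and N\"aher~\cite{MN90} spends $O(\log\log n)$ time per set. The same cost per search appears in the data structures of Dietz~\cite{Dietz89} and Kopelowitz~\cite{Kop12} for subsets of an ordered list. For keys of $O(\log n)$ bits, this is just the cost of ignoring that the searches are related and running each one in its own van Emde Boas tree. The question is whether dynamic searches for a common key can share work.

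It is proven here that in general they cannot. With polylogarithmic update time, $k$ searches along a path of a binary tree require $\Omega(k\log\log n)$ memory accesses, whatever word operations, hashing or randomization are used.

\subsection{Predecessor Search in Many Dynamic Sets}

The problem lies between two well studied ones.

\paragraph{Predecessor Queries:} A dynamic set of $O(\log n)$-bit integers can be searched and updated in $O(\log\log n)$ time~\cite{vEB77,Willard83}. Mehlhorn, N\"aher and Alt~\cite{MNA88} gave a matching lower bound for pointer machines. In the cell-probe model~\cite{Yao81}, Beame and Fich~\cite{BF02} came within a factor of $\log\log\log n$, and P\u{a}tra\c{s}cu and Thorup~\cite{PT06,PT07,PT14} obtained tight bounds, also for randomized data structures. All of these results concern a single search.

\paragraph{Fractional Cascading:} Each node of a bounded-degree graph holds a sorted set, called its \emph{catalog}. A query consists of a key and a path of $k$ nodes. Static catalogs of total size $n$ can be searched in $O(\log n+k)$ time~\cite{CG86}. The same bound is achievable with insertions only, provided that the update time is amortized~\cite{IA87,MN90}. With both insertions and deletions the query time is $O(\log n+k\log\log n)$~\cite{MN90}, and Dietz and Raman~\cite{DR91} studied worst-case versions. The extra factor has been avoided in specific geometric problems~\cite{Mor06,GK09}, and when only the predecessor in the union of the catalogs is needed~\cite{Nek10}.

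Afshani~\cite{Afs21} proved that a pointer machine needs $\Omega(\log n\sqrt{\log\log n})$ time for paths of length $O(\log n)$. His bound applies to insertions with polylogarithmic worst-case time, and to insertions and deletions with polylogarithmic amortized time. In the cell-probe model, nothing appears to have been known beyond the cost of one search and the size of the output.

\paragraph{The Setting Here:} The graph is a complete binary tree of height $k\le\frac12\log n$, there are at most $n$ updates, and keys have at most $\log n$ bits.\footnote{Logarithms are in base 2 unless a base is given.} The \emph{tag} of a key is the number formed by its last $\lceil\log\log n\rceil$ bits. A query is given a key and a leaf. It only has to return the sum of the tags of the key's predecessors in the catalogs on the path to that leaf, where a missing predecessor contributes $0$. It has to be correct with probability $2/3$.

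The memory consists of $w$-bit cells with $w$-bit addresses. A random string is available for free, and the initial memory may depend on it. A query is charged for the cells it reads, and an update only for the cells it writes. In particular, it makes no difference whether an update is handed a pointer to its position. Update time $t_u$ has one of two meanings:
\begin{itemize}
\item[(a)] Only insertions are supported, and each writes at most $t_u$ cells in expectation.
\item[(b)] Insertions and deletions are supported, and every sequence of $s\le n$ updates from the initial state writes at most $s\,t_u$ cells in expectation.
\end{itemize}
Theorem~\ref{thm:main} states that in both settings, if $w\,t_u\le 2^{(\log n)^{1/20}}$, then queries need $\Omega(k\log\log n)$ probes in expectation. This is matched for every $k$ by separate van Emde Boas trees, and for $k=\Theta(\log n)$ by the data structure of Mehlhorn and N\"aher. The exponent $1/20$ has not been optimized.

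\subsection{The Difficulties}

Three obstacles stand in the way.

The first is that lower bounds for separate searches do not add up, as the static case shows. Arguments that also apply to nondeterministic queries cannot help, because a predecessor can be verified with $O(1)$ probes. The remedy is to give each probe a \emph{scale}, which measures how many other queries make the same probe. In the hard distribution, the answer in a catalog is found at a random scale, and the query is forced to carry out a binary search for it. Catalogs that use disjoint ranges of scales therefore need disjoint sets of probes.

The second is that there are fewer than $\log n$ scales, so catalogs on one path must share ranges. Catalogs that share a range are placed far apart, and the deeper one depends on more bits of the path and fewer bits of the key. A probe is charged to a catalog only if it is \emph{local}, meaning that it is common among the queries that look alike to that catalog. Almost no probe is local to two catalogs.

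The third is that one must then show that many \emph{local} probes are needed. The encoding argument has to simulate a query through its non-local probes, while knowing only a small sample of the recently written cells. It cannot tell an unsampled new cell from an old one, so almost all of its simulations go wrong without notice. Section~\ref{sec:sim} gives the simulations signed weights under which the wrong ones cancel.

Several ingredients are taken from earlier work. Epochs of decreasing size are due to Fredman and Saks~\cite{FS89}, and publishing frequently probed cells is central in~\cite{PT06,PT07}. Charging disjoint probes to a tree of intervals follows Wilber~\cite{Wilber89} and P\u{a}tra\c{s}cu and Demaine~\cite{PD06}. Trading bits of one coordinate for bits of another is familiar from range counting~\cite{Pat07}. Cell sampling is from~\cite{PTW10,Lar12}, and the separate treatment of frequent and rare probes goes back to Katz and Trevisan~\cite{KT00}. Larsen, Weinstein and Yu~\cite{LWY18} used Chebyshev polynomials to cope with simulations that fail without notice. They extract a very small advantage in guessing one bit, whereas here the polynomials are used to estimate the statistics of entire runs.

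\subsection{Subsets of an Ordered List}

In the \emph{Predecessor Search on Dynamic Subsets of an Ordered Dynamic List Problem} (POLP) of~\cite{Kop12}, disjoint subsets of a list are maintained. A query is given a pointer to a node of the list and asks for its predecessor in one subset. Kopelowitz answers a query in $O(\log\log N)$ time for a list of size $N$. The lower bound shows that batching such queries does not help.

\begin{cor}
Consider a data structure for the POLP whose word size and worst-case expected update time are polylogarithmic in $N$. For every $k\le\frac14\log N$, finding the predecessors of one node in $k$ given subsets requires $\Omega(k\log\log N)$ probes in expectation.
\end{cor}

\begin{proof}
Let $n=\lfloor\sqrt N\rfloor$. As the initial memory, build a list that contains, for each possible key in increasing order, one element per tree node followed by one query element. The list has at most $N$ elements, and their handles depend only on the random string. Let each catalog be the subset of the elements that correspond to its tree node and its keys. Now apply Theorem~\ref{thm:main} in setting (a). The catalog of the root is empty in its proof.
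\end{proof}

\section{The Lower Bound}\label{sec:lb}

Throughout, $n$ is sufficiently large, $\ell=\log n$, and $w\,t_u\le 2^{\ell^{0.05}}$ with $t_u\ge1$. Set
\[
\Lambda=4^{\lceil \ell^{0.05}\rceil},\quad D=2^g=\Lambda^{20},\quad h=\lfloor 0.02\log_5\ell\rfloor,\quad E=5^h,\quad K=\Big\lfloor\frac{\ell}{4gE}\Big\rfloor,\quad L=KE .
\]
Then $E=\Theta(\ell^{0.02})$, $gE=\Theta(\ell^{0.07})$ and $K=\Theta(\ell^{0.93})$. Also $w,t_u\le\sqrt\Lambda$, and $\Lambda$ exceeds every fixed power of $\ell$. For real $s$, let $n_s=2^kD^s$. Notice that $n_L\le n^{3/4}$.

\subsection{The Hard Distribution}

The query is a uniformly random pair $q=(b,x)$, independent of everything else. The string $b\in\{0,1\}^k$ names a leaf, and the search key is $x\in\{0,1\}^{k+gL}$ followed by the tag $L$.

\paragraph{Blocks:} Let $\delta\in\{1,\dots,k\}$ be a depth and $j\in\{0,\dots,L\}$ a level. The \emph{$(\delta,j)$-block} of $q$ is the set of queries that agree with $q$ on the first $\delta$ bits of $b$ and on the first $k-\delta+gj$ bits of $x$. For each $\delta$ there are $n_j$ such blocks, all of the same size. The queries of a block pass through one node of depth $\delta$, and their values of $x$ form an interval.

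\paragraph{Intervals and coins:} Depth $\delta$ is assigned the \emph{range} $[rE,(r+1)E]$, where $r=\delta\bmod K$. Each range is the root of a binary tree of intervals, in which $J=[j,j+5d]$ has the children
\[
[j+d,\,j+2d]\qquad\text{and}\qquad[j+3d,\,j+4d].
\]
The leaves have length $1$, and so there are $h$ levels of internal intervals. For every depth $\delta$, every internal interval $J=[j,j+5d]$ of its range, and every $(\delta,j+d)$-block, an independent fair coin selects a child of $J$. These $n_{j+d}$ coins are the \emph{coins of $(\delta,J)$}.

For each $\delta$, a query descends the tree of intervals by following the coins of its blocks. It \emph{reaches} the intervals on the way, and it ends at a leaf $[e,e+1]$. Denote this $e$ by $e_\delta(q)$.

\paragraph{Catalogs:} All of the coins on the way to $[e,e+1]$ belong to blocks of level at most $e$. Hence $e_\delta$ is constant on the $(\delta,e_\delta(q))$-block of $q$, and for each $\delta$ these blocks partition the queries. Each such block contributes one key to the catalog of its node, namely its smallest $x$ followed by the tag $e$. The predecessor of a search key is then the key of the query's own block, and so the correct answer is $\sum_\delta e_\delta(q)$. At most $kn_e$ keys have tag $e$.

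\begin{lemma}\label{lem:epochs}
In each of the settings (a) and (b) there is a random sequence of at most $n$ updates that produces these catalogs. It ends with consecutive periods, called epochs $L,L-1,\dots,0$, such that:
\begin{itemize}
\item[(A)] The expected number of cells written from the start of epoch $e$ onwards is at most $\Lambda n_e$.
\item[(B)] For $J=[j,j+5d]$, the coins of $(\delta,J)$ are independent of the triple formed by the random string, all other coins, and the memory at the start of epoch $j+4d$.
\end{itemize}
\end{lemma}

\begin{proof}
Call $j+4d$ the \emph{date} of $J$. The keys with tag $e$ depend only on the coins of the ancestors of $[e,e+1]$, whose dates exceed $e$.

In setting (a), epoch $e$ inserts the keys with tag $e$. Property (B) follows from the previous paragraph. The expectation in (A) is at most $2kt_un_e$.

In setting (b), deletions are used to spread the amortized cost, as they are in~\cite{Afs21}. The procedure $\mathrm{Run}(e)$ performs $D$ \emph{iterations}. An iteration tosses afresh the coins of date $e$, inserts the keys with tag $e$, calls $\mathrm{Run}(e-1)$ if $e>0$, and deletes the keys with tag $e$. An execution of $\mathrm{Run}(L)$ has $D^{L-e+1}$ iterations of level $e$, and so at most $n'=2(L+1)kDn_L\le n$ updates. Stop this execution after the insertions of a uniformly random iteration of level $0$. The coins are those tossed most recently, and epoch $e$ starts when the current iteration of level $e$ starts. This gives (B). The current iteration of level $e$ is uniform among the iterations of that level, so even if it were completed its expected number of writes would be at most $t_un'/D^{L-e+1}=2(L+1)kt_un_e\le\Lambda n_e$.
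\end{proof}

\subsection{Classifying Probes}

Given the random string, the query algorithm is a decision tree for each $q$. Assume without loss of generality that it never probes a cell twice. Its $i$th probe is said to be made in \emph{round} $i$.

Fix the random string and the final memory. Let $p_i(\alpha)$ be the fraction of all queries that probe address $\alpha$ in round $i$. The \emph{scale} of such a probe is the real number $s$ with $p_i(\alpha)=1/n_s$.

For a depth $\delta$ with range $[rE,(r+1)E]$, the $(\delta,rE)$-blocks are called the \emph{regions} of $\delta$. Let $\varphi_i(\rho,\alpha)$ be the fraction of the queries in region $\rho$ that probe $\alpha$ in round $i$. A probe to $\alpha$ in round $i$ by a query in $\rho$ is \emph{$\delta$-local} if its scale lies in the open interval $(rE,(r+1)E)$ and $\varphi_i(\rho,\alpha)\ge2^{-K/3}$.

Let $\tau$ be the expected number of probes of the query.

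\begin{lemma}\label{lem:excl}
The sum over all depths $\delta$ of the expected number of $\delta$-local probes is at most $2\tau$.
\end{lemma}

\begin{proof}
A probe can be local to $\delta$ and to $\delta'>\delta$ only if the two depths have the same range, and then $\delta'-\delta\ge K$. Let $N=n_{rE}$ be the number of regions of each. Together, a region of $\delta$ and a region of $\delta'$ fix $\delta'$ bits of $b$ and $k-\delta+grE$ bits of $x$. So their intersection contains at most a $2^{-K}/N$ fraction of the queries.

Fix a round $i$ and an address $\alpha$ whose scale is in the range, so that $p_i(\alpha)\le1/N$. For each of the two depths, at most $p_i(\alpha)N2^{K/3}\le2^{K/3}$ regions have $\varphi_i(\rho,\alpha)\ge2^{-K/3}$. The fraction of queries whose probe in round $i$ goes to $\alpha$ and is local to both depths is therefore at most
\[
p_i(\alpha)N2^{K/3}\cdot2^{K/3}\cdot2^{-K}/N=p_i(\alpha)\,2^{-K/3}.
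\]
Summing over $i$ and $\alpha$ and taking expectations gives $\tau2^{-K/3}$. A probe that is local to $c$ depths is counted $c\le1+\binom c2$ times, so the total is at most $\tau+k^2\tau2^{-K/3}\le2\tau$.
\end{proof}

\subsection{Counting Probes}

Assume that $\tau\le kh$, since otherwise there is nothing to prove. Say that a cell \emph{belongs} to range $[rE,(r+1)E]$ if it was last written in an epoch $e$ with $rE<e\le(r+1)E$. Let $\mu_\delta$ be the expected number of probes to cells that belong to the range of $\delta$. A range is shared by at most $\lceil k/K\rceil$ depths, so $\sum_\delta\mu_\delta\le\lceil k/K\rceil kh$. Hence at least $k/2$ depths satisfy
\begin{equation}\label{eq:good}
\mu_\delta\le2\lceil k/K\rceil h=O(\ell^{0.07}\log\ell).
\end{equation}
Call these depths \emph{good}.

A query that reaches an internal interval $J$ at depth $\delta$ \emph{pays for $(\delta,J)$} if it makes a $\delta$-local probe whose scale is in the interior of $J$, but not in the child that its coin selects. The next lemma is proven in Sections~\ref{sec:sim} and~\ref{sec:guess}.

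\begin{lemma}\label{lem:pay}
For every good depth $\delta$ and every internal interval $J$ of its range,
\[
\Pr[q\text{ pays for }(\delta,J)]\ \ge\ \tfrac12\Pr[q\text{ reaches }J]-\Pr[q\text{ reaches }J\text{ and is answered wrongly}]-O(1/E).
\]
\end{lemma}

Sum this inequality over the at most $2^h$ intervals on one level of the tree of intervals. Exactly one of them is reached, and $2^h/E=o(1)$. So the query pays for the interval it reaches on that level with probability at least $\frac12-\frac13-o(1)\ge\frac17$.

Payments on different levels use different probes, because the selected child contains all of the later intervals. Each good depth therefore has at least $h/7$ local probes in expectation. Lemma~\ref{lem:excl} gives $2\tau\ge kh/14$. As $h=\Theta(\log\log n)$, this yields the main result.

\begin{theorem}\label{thm:main}
Let $n$ be sufficiently large and let $1\le k\le\frac12\log n$. Consider a randomized cell-probe data structure that maintains catalogs of $(\log n)$-bit keys on a complete binary tree of height $k$, in setting (a) or (b), with $w\,t_u\le2^{(\log n)^{1/20}}$. Suppose that, given a key and a leaf, it returns the sum of the tags of the predecessors along the root-to-leaf path with probability at least $2/3$. Then some query, after some sequence of at most $n$ updates, makes $\Omega(k\log\log n)$ probes in expectation.
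\end{theorem}

\section{Simulating Queries from a Short Message}\label{sec:sim}

Fix a good depth $\delta$ and an internal interval $J=[j,j+5d]$ of its range. From now on, regions are those of $\delta$. An \emph{encoder}, who sees everything except the query, sends a message to a \emph{decoder}. The message is much shorter than the number of coins of $(\delta,J)$, and yet it allows the decoder to learn how the queries behave.

The following parameters are used:
\[
T=\lceil\ell^{1.03}\rceil,\qquad t=\lceil\ell^{0.1}\rceil,\qquad P=(T+1)^t,\qquad \theta=D^{-E},\qquad V=2^{\lceil\ell^{0.7}\rceil}.
\]
All runs are cut off after $T$ probes. Choose an integer $\gamma\in[K/8,K/4]$ uniformly and independently of everything else, and set
\[
\beta=2^{-\gamma},\qquad\sigma=\beta V^{t+2}.
\]
Since $t\log V=O(\ell^{0.8})=o(K)$, it holds that $\sigma\le1/V$. Each of $\Lambda$, $T$, $P$ and $\theta^{-t}$ is $V^{o(1)}$.

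The decoder's \emph{side information} consists of $\gamma$, the random string, all coins except those of $(\delta,J)$, and the memory at the start of epoch $j+4d$. By (B), it is independent of the coins of $(\delta,J)$.

\subsection{Published Cells}

The encoder first \emph{publishes} the address and final content of
\begin{itemize}
\item every cell written from the start of epoch $j$ onwards, and
\item every cell $\alpha$ with $p_i(\alpha)\ge1/n_{j+1/2}$ for some $i\le T$.
\end{itemize}
By (A), the expected number of published cells is at most $\Lambda n_j+Tn_{j+1/2}$.

The \emph{base memory} is the memory at the start of epoch $j+4d$, overwritten by the published cells. The decoder knows it. Let $W$ be the set of unpublished cells that were written from the start of epoch $j+4d$ onwards. Outside of $W$, the base memory equals the final memory, whose contents are called \emph{true}. Every cell of $W$ belongs to the range of $\delta$, and $\Ex|W|\le\Lambda n_{j+4d}$.

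The rest of the message consists of $t+2$ \emph{samples}. A sample is a subset of $W$, sent together with its true contents. In the remainder of this section the updates, the random string and $\gamma$ are fixed.

\subsection{Choosing Samples}

A \emph{random sample} contains each cell of $W$ independently with probability $\theta$. The first tool is a way to estimate, from a random sample, whether a given set of cells is empty.

\begin{lemma}\label{lem:poly}
There are functions $R$ and $\hat R$ on $\{0,\dots,T\}$ such that:
\begin{itemize}
\item $R(0)=1$, and $0\le R(m)\le1/(\Lambda P)$ for $m\ge1$.
\item If $X$ is binomial with parameters $m\le T$ and $\theta$, then $\Ex\hat R(X)=R(m)$.
\item The number $H=\theta^{-t}\max|\hat R|$ is $V^{o(1)}$, and $H\ge\theta^{-t}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $C$ be the Chebyshev polynomial of degree $a=\lceil\sqrt T\rceil$. Then $|C|\le1$ on $[-1,1]$, and $C(1+1/T)\ge1+a^2/T\ge2$. With $c=\lceil\log(\Lambda P)\rceil$, define
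\[
R(m)=\left(\frac{C(1+(1-m)/T)}{C(1+1/T)}\right)^{2c}.
\]
This satisfies the first claim. Its degree is $\kappa=2ca=O(\ell^{0.615}\log\ell)\le T$.

Write $R(m)=\sum_{y\le\kappa}r_y\binom my$. The coefficient $r_y$ is the $y$th forward difference of $R$ at $0$, so $|r_y|\le2^y$. Define $\hat R(X)=\sum_{y\le\kappa}r_y\theta^{-y}\binom Xy$. The second claim follows from $\Ex\binom Xy=\theta^y\binom my$. Finally, $\hat R(0)=1$ and $|\hat R|\le2(2T/\theta)^\kappa$, so $\log H=O((t+\kappa)gE)=O(\ell^{0.685}\log\ell)$.
\end{proof}

Consider a sum $X=\sum_ac_a\xi_a$, where the $c_a\ge0$ are constants and $|\xi_a|\le H$. Suppose that $\xi_a$ depends only on which cells of a set $S_a\subseteq W$ are in the random sample, where $|S_a|\le T$. The \emph{mass} of $X$ is $\sum_ac_a$. Its \emph{load} is the maximum over cells $\alpha$ of $\sum_{a:\alpha\in S_a}c_a$.

\begin{lemma}\label{lem:sample}
For any $n^2$ such sums there is a sample of at most $2\theta|W|$ cells on which each of the sums satisfies
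\[
|X-\Ex X|\le2H\Lambda\sqrt{T\cdot\mathrm{load}\cdot\mathrm{mass}}.
\]
\end{lemma}

\begin{proof}
McDiarmid's inequality~\cite{McD89} states that if changing the $y$th of several independent variables changes $X$ by at most $u_y$, then $\Pr[|X-\Ex X|\ge v]\le2\exp(-2v^2/\sum_yu_y^2)$. Adding or removing cell $\alpha$ changes $X$ by at most $2H\sum_{a:\alpha\in S_a}c_a$. The squares of these bounds add up to at most $4H^2T\cdot\mathrm{load}\cdot\mathrm{mass}$. So each sum fails with probability at most $2e^{-2\Lambda^2}<1/(2n^2)$. By Markov's inequality, the sample is too large with probability at most $1/2$.
\end{proof}

The encoder chooses the samples one after another by this lemma, each in view of the earlier ones. There are at most $n^{5/4}$ queries and $PT=n^{o(1)}$, so no application below involves more than $n^2$ nonempty sums.

\subsection{Paths and Lists}

Sampling can only estimate sums of small load. The decoder therefore has to identify the cells that are probed too often within a region, and set them aside.

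A \emph{pattern} is a set $I\subseteq\{1,\dots,T\}$ of at most $t$ rounds. There are at most $P$ patterns. Write $I_{<i}$ for the rounds of $I$ that precede $i$. The \emph{path} $(q,I)$ is the run of query $q$ that receives true contents in the rounds of $I$ and base contents in all other rounds. Its address in round $i$ depends only on $q$ and $I_{<i}$.

For every region $\rho$, round $i$ and pattern $I=I_{<i}$, a \emph{list} $\List(\rho,I,i)$ of addresses is constructed below. For $q\in\rho$, round $i$ of the path $(q,I)$ is \emph{open} if it probes an address in $W\setminus\List(\rho,I_{<i},i)$. The path is \emph{valid} if every round of $I$ is open. An open round that is not in $I$ is a \emph{miss}.

Validity depends only on the lists of patterns smaller than $I$. Given those lists and a sample, the decoder can tell whether $(q,I)$ is valid with all the cells of its rounds in $I$ sampled. If it is, then the decoder can follow the entire path.

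For $I=I_{<i}$, let $M(\rho,I,i,\alpha)$ be the fraction of $q\in\rho$ for which $(q,I)$ is valid and probes $\alpha$ in round $i$.

\begin{lemma}\label{lem:lists}
From $t$ samples the decoder can compute lists such that $|\List(\rho,I,i)|\le2\theta^{-t}/\beta$, and such that $M(\rho,I,i,\alpha)\le\beta V^{|I|}$ for every $\alpha\notin\List(\rho,I,i)$.
\end{lemma}

\begin{proof}
The lists are built by induction on $s=|I|$, with a new sample for each $s\ge1$. Let $\hat M(\rho,I,i,\alpha)$ be $\theta^{-s}$ times the fraction of $q\in\rho$ that are counted in $M(\rho,I,i,\alpha)$ and whose $s$ cells in the rounds of $I$ are all sampled. Put $\alpha$ in the list if $\hat M\ge\beta V^s/2$. The size bound follows from $\sum_\alpha\hat M\le\theta^{-s}$.

For $s=0$, $\hat M=M$. For $s\ge1$, $\hat M$ is a sum with mean and mass $M$. A cell that is read in a round of $I$ is unlisted for a smaller pattern, so by induction the load is at most $t\beta V^{s-1}$. Lemma~\ref{lem:sample} gives a sample with $|\hat M-M|\le V^{o(1)}\sqrt{\beta V^{s-1}M}$. If $M>\beta V^s$, then this error is at most $M/2$, and so $\alpha$ is listed.
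\end{proof}

\subsection{Cancelling the Wrong Paths}

The \emph{reference run} of $q$ receives true contents in its open rounds and base contents in the others. Here a round is open if its address is in $W\setminus\List(\rho,I,i)$, where $I$ is the set of earlier open rounds. The reference run is followed only as long as it has had at most $t$ open rounds. It agrees with the true run at least until it probes a listed cell of $W$.

A \emph{term} is a triple $(q,I,i)$ in which $i\le T+1$, $I=I_{<i}$, and $(q,I)$ is valid. Its \emph{weight} is $R(m)$, where $m$ is the number of misses before round $i$. A term without misses is a prefix of the reference run and has weight $1$. Every other term has weight between $0$ and $1/(\Lambda P)$.

A \emph{family} $\Fam$ is a set of terms with queries from one region $\rho$, which has at most one term for each pair $(q,I)$. In addition, the decoder must be able to decide whether a term is in $\Fam$ when given the contents that its path reads before round $i$. Let $M(\Fam)=|\Fam|/|\rho|$, and let $\omega(\Fam)$ be the total weight of $\Fam$ divided by $|\rho|$.

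\begin{lemma}\label{lem:est}
For any collection of families of which at most $n^2$ are nonempty, one more sample allows the decoder to compute estimates $\hat\omega(\Fam)$ with
\[
|\hat\omega(\Fam)-\omega(\Fam)|\le\sigma/4+M(\Fam)/\sqrt V .
\]
\end{lemma}

\begin{proof}
For a term $(q,I,i)$, let $\xi=0$ unless all the cells of the rounds in $I$ are sampled. Otherwise let $\xi=\theta^{-|I|}\hat R(X)$, where $X$ is the number of misses before round $i$ whose cells are sampled. A path probes distinct cells, so by Lemma~\ref{lem:poly} the mean of $\xi$ is the weight of the term, and $|\xi|\le H$.

Let $\hat\omega(\Fam)$ be the sum of $\xi/|\rho|$ over $\Fam$. The decoder can compute it. Indeed, it can follow every path with $\xi\ne0$, and the sampled misses of such a path are the rounds outside $I$ whose addresses are sampled and unlisted.

The mass of this sum is $M(\Fam)$, and each $\xi$ depends only on cells of open rounds. For a fixed cell, pattern and round, Lemma~\ref{lem:lists} shows that at most a $\beta V^t$ fraction of $\rho$ has a valid path on which that round is open and probes that cell. The load is thus at most $PT\beta V^t=PT\sigma/V^2$. By Lemma~\ref{lem:sample}, the error is at most $V^{-1+o(1)}\sqrt{\sigma M(\Fam)}\le\sigma/4+M(\Fam)/\sqrt V$.
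\end{proof}

\section{Guessing the Coins}\label{sec:guess}

The decoder now estimates the scales of local probes and uses them to guess the coins. The message is too short for these guesses to be better than chance, and a wrong guess will be seen to imply a payment.

\subsection{Estimating Scales}

Say that $q$ is \emph{on track} in round $i$ if, before round $i$, its reference run has read only true contents and has had at most $t$ open rounds. Its probe in round $i$ is then the true one. Let $f_i(\rho,\alpha)$ be the fraction of $q\in\rho$ that are on track in round $i$ and probe $\alpha$ in it.

For each $\rho$, $i\le T$ and $\alpha$, take the family of the terms $(q,I,i)$ with $q\in\rho$ whose paths probe $\alpha$ in round $i$. Denote its values of $M$, $\omega$ and $\hat\omega$ by $M_i(\rho,\alpha)$, $\omega_i(\rho,\alpha)$ and $\hat\omega_i(\rho,\alpha)$, where the estimates come from one application of Lemma~\ref{lem:est}. Omitting the arguments,
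\begin{equation}\label{eq:basic}
\omega_i\ge f_i,\qquad\sum_\alpha\omega_i\le1+1/\Lambda,\qquad\sum_\alpha M_i\le P,\qquad|\hat\omega_i-\omega_i|\le\sigma/4+M_i/\sqrt V.
\end{equation}

The address $\alpha$ is \emph{marked} for $(\rho,i)$ if $\hat\omega_i(\rho,\alpha)\ge\sigma$. Let $\hat\varphi_i(\rho,\alpha)$ equal $\hat\omega_i(\rho,\alpha)$ if $\alpha$ is marked, and $0$ otherwise. Let $\hat p_i(\alpha)$ be the average of $\hat\varphi_i(\rho,\alpha)$ over all regions. For a marked address, \eqref{eq:basic} gives $\hat\varphi_i\le\frac43(\omega_i+M_i/\sqrt V)$. Hence
\begin{equation}\label{eq:total}
\sum_\alpha\hat\varphi_i(\rho,\alpha)\le3\quad\text{for every }\rho,\qquad\text{and}\qquad\sum_\alpha\hat p_i(\alpha)\le3 .
\end{equation}

\paragraph{The guessing rule:} A run of a query in $\rho$ \emph{stops} in the first round $i$ whose address $\alpha$ is unpublished, is marked for $(\rho,i)$, and has $\hat p_i(\alpha)\ge1/n_{j+5d-1/2}$. It then guesses the lower child of $J$ if $\hat p_i(\alpha)>1/n_{j+5d/2}$, and the upper child otherwise.

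Suppose instead that the run halts after $i-1\le T$ probes without having stopped. Let $e$ be its output minus $\sum_{\delta'\ne\delta}e_{\delta'}(q)$, a sum that is known from the side information. If a child of $J$ contains $[e,e+1]$, then the run guesses that child, in round $i$.

The \emph{guess of $q$} is the guess of its reference run, provided that it is made after at most $t$ open rounds. In all other cases $q$ has no guess. A guess is \emph{right} if it is the child selected by the coin of $(\delta,J)$ for the block of $q$.

\subsection{Guesses Are No Better than Chance}

\begin{lemma}\label{lem:chance}
$\Pr[q\text{ reaches }J\text{ and has a right guess}]\le\frac12\Pr[q\text{ reaches }J]+O(1/\Lambda)$.
\end{lemma}

\begin{proof}
For a $(\delta,j+d)$-block $z$ and a child $c$ of $J$, let $G_z(c)$ be the fraction of the queries in $z$ that guess $c$. Take the family of the terms $(q,I,i)$ with $q\in z$ whose paths guess $c$ in round $i$. Its terms without misses correspond exactly to the queries counted in $G_z(c)$. Its other terms have total weight at most $|z|/\Lambda$.

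Apply Lemma~\ref{lem:est} to these families with the last sample, and multiply the estimates by $|\rho|/|z|\le1/\theta$, where $\rho$ is the region containing $z$. Since $(\sigma/4+P/\sqrt V)/\theta\le1/\Lambda$, the decoder obtains numbers $\hat G_z(c)$ within $2/\Lambda$ of $G_z(c)$.

The whole message lists, in expectation, at most
\[
\Lambda n_j+Tn_{j+1/2}+2(t+2)\theta\Lambda n_{j+4d}=O(\Lambda^2n_{j+1/2})
\]
cells, since $\theta n_{j+4d}\le n_j$. It therefore has a prefix-free encoding of expected length $O(\Lambda^3n_{j+1/2})$. The number of coins of $(\delta,J)$ is $n_{j+d}\ge\Lambda^{10}n_{j+1/2}$.

Let $B_z$ be the coin of $z$, and let $\epsilon_z$ be the distance from $\frac12$ of its conditional probability of selecting the lower child, given the side information and the message. The coins are independent of each other and of the side information. So the amounts of information that the decoder has on the individual coins add up to at most the expected length of the message. By Pinsker's inequality the information on $B_z$ is at least $2\Ex\epsilon_z^2$. Thus the average of $\Ex\epsilon_z^2$ over $z$ is $O(\Lambda^{-7})$, and the average of $\Ex\epsilon_z$ is $O(\Lambda^{-3})$.

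Whether the queries of $z$ reach $J$ is determined by the side information. The two numbers $\hat G_z(c)$ are known to the decoder, and their sum is at most $1+4/\Lambda$. Hence, given what the decoder knows, the expectation of $G_z(B_z)$ is at most $\frac12+4/\Lambda+2\epsilon_z$. Averaging over $z$ completes the proof.
\end{proof}

\subsection{Exceptional Queries}

The following observation is used several times. If $u$ and $v$ are nonnegative functions on addresses and $N>0$, then
\begin{equation}\label{eq:compare}
\sum_{\alpha:\ v(\alpha)>Nu(\alpha)}u(\alpha)\ \le\ \frac1N\sum_\alpha v(\alpha).
\end{equation}

A query is \emph{regular} in round $i$ if it is on track, its address $\alpha$ is marked for $(\rho,i)$, and $M_i(\rho,\alpha)\le f_i(\rho,\alpha)\sqrt V/4$. In this case \eqref{eq:basic} gives $\hat\varphi_i\ge\frac34f_i-\frac14\sigma\ge\frac34f_i-\frac14\hat\varphi_i$, and so $f_i\le2\hat\varphi_i$. Averaging over the regions,
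\begin{equation}\label{eq:regular}
\text{the fraction of queries that are regular in round $i$ and probe $\alpha$ in it is at most }2\hat p_i(\alpha).
\end{equation}

A query $q\in\rho$ is \emph{exceptional} if one of the following holds. In items 2--5, $i\le T$ is any round, $\alpha$ is the address of the true probe of $q$ in that round, and all functions are evaluated at $\rho$ and $\alpha$.
\begin{enumerate}
\item The true run makes more than $T$ probes, or more than $t$ probes to cells that belong to the range of $\delta$.
\item The cell $\alpha$ belongs to the range of $\delta$, and $\beta/V\le\varphi_i\le\sigma V$.
\item The address $\alpha$ is in some list $\List(\rho,I,i)$, and $\varphi_i<\beta/V$.
\item The query is on track in round $i$, and at least one of the following holds:
\[
\varphi_i>\Lambda^2f_i,\qquad M_i>f_i\sqrt V/4,\qquad\hat\varphi_i>\Lambda^2\varphi_i,\qquad\hat p_i>\Lambda^2p_i .
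\]
\item The query is regular in round $i$, and either $p_i>\Lambda^2\hat p_i$, or $\alpha\in W$ and $\hat p_i<1/n_{j+5d-1/2}$.
\end{enumerate}

\begin{lemma}\label{lem:exc}
The query is exceptional with probability $O(1/E)$.
\end{lemma}

\begin{proof}
By Markov's inequality and \eqref{eq:good}, item 1 has probability at most $kh/T+\mu_\delta/t=O(\ell^{-0.03}\log\ell)$.

The true runs and $\varphi_i$ do not depend on $\gamma$. For a given probe, item 2 holds only if $\gamma$ falls in an interval of length $(t+4)\log V$. So item 2 has probability $O(\mu_\delta t\log V/K)=O(\ell^{-0.06}\log\ell)$.

For each $\rho$ and $i$, the lists contain at most $2P\theta^{-t}/\beta$ addresses in total. So item 3 has probability at most $2TP\theta^{-t}/V$.

For item 4, apply \eqref{eq:compare} with $(u,v)$ equal to $(f_i,\varphi_i)$, $(f_i,M_i)$ and $(\varphi_i,\hat\varphi_i)$ in each region, and with $(u,v)=(p_i,\hat p_i)$. By \eqref{eq:basic} and \eqref{eq:total}, the probability is at most $T(7/\Lambda^2+4P/\sqrt V)$.

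For item 5, use \eqref{eq:regular}. The first alternative has probability at most $2T/\Lambda^2$, by \eqref{eq:compare} with $(u,v)=(\hat p_i,p_i)$. The second has probability at most $2T\,\Ex|W|/n_{j+5d-1/2}\le2T\Lambda/\Lambda^{10}$.

Each of these bounds is $O(1/E)$.
\end{proof}

\begin{lemma}\label{lem:wrong}
Suppose that $q$ reaches $J$, is not exceptional, and is answered correctly. Then $q$ has a right guess or pays for $(\delta,J)$.
\end{lemma}

\begin{proof}
The first step is to show that $q$ stays on track until its reference run stops or halts. Suppose that $q$ is on track in round $i$ and probes $\alpha$.
\begin{itemize}
\item If $\alpha\notin W$, then the base content is true.
\item If $\alpha\in W$ is unlisted, then the round is open and the true content is read. By item 1 this happens at most $t$ times.
\item If $\alpha\in W$ is listed, then items 3 and 2 give $\varphi_i>\sigma V$. Item 4 gives $f_i\ge\sigma V/\Lambda^2\ge2\sigma$ and $M_i\le f_i\sqrt V/4$. By \eqref{eq:basic}, $\hat\omega_i\ge\frac34f_i-\frac14\sigma\ge\sigma$. So $\alpha$ is marked and $q$ is regular. Item 5 gives $\hat p_i(\alpha)\ge1/n_{j+5d-1/2}$. Cells of $W$ are unpublished, and so the run stops in round $i$.
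\end{itemize}
By item 1, the run stops or halts within $T$ probes. If it halts without stopping, then it outputs the correct sum, from which $e_\delta(q)$ is recovered. As $q$ reaches $J$, the guess is right.

Otherwise the run stops at a true probe, in some round $i$ and at some address $\alpha$. Then $\alpha$ is marked, and by item 4 the query is regular. Let $s$ be the scale of the probe, and define $\hat s$ by $\hat p_i(\alpha)=1/n_{\hat s}$. By items 4 and 5, $p_i(\alpha)$ and $\hat p_i(\alpha)$ differ by a factor of at most $\Lambda^2=D^{1/10}$, so $|s-\hat s|\le\frac1{10}$.

Since $\alpha$ is unpublished, $s>j+\frac12$. Since $\hat s\le j+5d-\frac12$, also $s<j+5d$. Thus $s$ is in the interior of $J$. Item 4 gives $\varphi_i\ge\hat\varphi_i/\Lambda^2\ge\sigma/\Lambda^2\ge\beta\ge2^{-K/3}$, and so the probe is $\delta$-local.

The guess is the child on the same side of the midpoint $j+5d/2$ as $\hat s$, with a tie going to the upper child. Both children are at distance $d/2\ge\frac12$ from the midpoint. So if the guess is wrong, then $s$ is not in the selected child, and $q$ pays for $(\delta,J)$.
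\end{proof}

\subsection{The Bottom Line}

By Lemma~\ref{lem:wrong}, a query that reaches $J$ has a right guess, or is answered wrongly, or is exceptional, or pays for $(\delta,J)$. Lemma~\ref{lem:chance} bounds the first case by $\frac12\Pr[q\text{ reaches }J]+O(1/\Lambda)$, and Lemma~\ref{lem:exc} bounds the third by $O(1/E)$. Rearranging gives Lemma~\ref{lem:pay}.

Whether a query pays is determined by the true runs and the coins alone. It does not depend on $\gamma$ or on the samples, which were chosen separately for each $(\delta,J)$. The payments can therefore be added over all depths and intervals, as was done in Section~\ref{sec:lb}. This completes the proof of Theorem~\ref{thm:main}.

\end{document}
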